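\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tm}{\widetilde m}
\newcommand{\eps}{\epsilon}

\title{An Exploratory Actor-Critic Algorithm for Compatible Function
Approximation: Polynomial Complexity without Coverage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies actor-critic learning when the only structural assumption is
compatibility: the advantage function of each policy of a linear actor is linear
in the actor's features. State values may be arbitrary, and nothing is assumed
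about policies outside the actor's class. Global guarantees for natural
actor-critic methods supplement compatibility with a coverage condition, such as
feature excitation or concentrability. We show that no such condition is needed.
For an actor with per-action intercepts, we give an algorithm that finds an
$\eps$-optimal policy in an episodic Markov decision process with stochastic
transitions, using polynomially many episodes and arithmetic operations. It needs
neither a simulator nor an optimization oracle. For an actor without intercepts,
the same holds for any fixed number of actions. The algorithm searches for
exploration rewards on which the critic remains well specified, and it finds them
by calibrating a predictor of past actions. As an application, zero compatible
approximation error for a softmax layer implies polynomial-time learning.
\end{abstract}

\section{Introduction}
Consider policy optimization over a horizon $H$, in the two-level form that
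underlies natural actor-critic methods:
\begin{equation}\label{eq:bilevel}
\max_x\ J(\pi_x),\qquad
w_h^\star(x)\in\arg\min_{w}\ \E^{\pi_x}\Big[\big(Q_h^{\pi_x}(s_h,a_h)
-V_h^{\pi_x}(s_h)-\ip{w}{\phi(s_h,a_h)-\bar\phi_x(s_h)}\big)^2\Big].
\end{equation}
Here $J$ is the expected return, $\pi_x$ is a policy that scores actions linearly
in features $\phi\in\R^d$, and $\bar\phi_x(s)$ is its mean feature at state $s$.
The \emph{actor} solves the outer problem. The \emph{critic} solves the inner
problem, whose solution is the natural gradient for a softmax actor
\cite{kakade01}. We call the features \emph{compatible} when the critic's
residual vanishes for every $x$.

Hong, Wai, Wang and Yang \cite{hong} treated actor-critic as a bilevel problem and
proved global convergence of a two-timescale method. Besides linear action values
for all policies, their theorem requires every policy to excite all feature
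directions, which makes the inner problem strongly convex. It also requires a
concentrability bound, which relates the data to an optimal policy. These two
conditions assume that exploration has already been solved. They fail, or hold
with exponentially bad constants, as soon as the reward lies behind a long
sequence of correct actions. This raises the question:
\emph{is a critic that is correct on the actor's own policies enough for
efficient learning?}

The usual remedy is an exploration bonus, but compatibility does not make the
advantages of a bonus linear. Methods based on Bellman backups do not apply
either, because state values are not represented. We answer the question
affirmatively, in the forms listed in Table~\ref{tab:main}. The contributions are
as follows.
\begin{itemize}
\item We give an exploratory actor-critic algorithm ({\sf EAC}) that finds an
$\eps$-optimal policy under compatibility alone. Its running time is polynomial
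for an actor with per-action intercepts (Theorem~\ref{th:I}). Without intercepts,
it is polynomial for a fixed number of actions (Theorem~\ref{th:II}). We know of
no earlier polynomial bound under this assumption, even for sample complexity.
\item We show that compatibility extends from the true reward to a large family
of other rewards (Lemma~\ref{lem:sampler}). The family is determined by an unknown
subspace, the span of the critic's solutions. We then show that a calibrated
backward predictor produces vectors close to this subspace before any reward has
been observed (Lemma~\ref{lem:cal}).
\item We apply the results to log-linear policies, where the assumption is zero
compatible approximation error (Corollary~\ref{cor:nac}).
\end{itemize}
These are tractability results. The degrees of the polynomials are very large,
compatibility must hold exactly, and the setting is episodic.

\begin{table}[t]
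\centering\small
\caption{Guarantees with $d$ features and $A$ actions. The first two rows concern
discounted problems. The normalization of the features differs between rows.}
\label{tab:main}
\smallskip
\begin{tabular}{llll}
\toprule
& Linear quantity & Further requirement & Polynomial time\\
\midrule
\cite{hong} & $Q^\pi$, all policies & excitation, concentrability & yes\\
\cite{yin} & $Q^\pi$, all policies & simulator & yes\\
\cite{weisz} & $Q^\pi$, all policies & none & no (samples only)\\
\cite{ke} & $Q^\pi$, all policies & deterministic transitions & yes\\
\cite{gm1} & Bellman backups & none & for fixed $A$\\
\cite{fan} & Bellman backups & none & yes\\
\midrule
Theorem~\ref{th:I} & advantages, actor with intercepts & none & yes\\
Theorem~\ref{th:II} & advantages, actor without intercepts & none & for fixed $A$\\
\bottomrule
\end{tabular}
\end{table}

The assumptions and the algorithm are given in \S\ref{sec:alg}. The main results
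and their analysis are in \S\ref{sec:main}, and \S\ref{sec:nac} treats log-linear
policies. The appendices prove all the lemmas.

\subsection{Related Works}
Compatible critics were introduced in \cite{sutton,konda}. Global rates for natural
policy gradient methods combine a bound on the critic's approximation error with
a relative condition number, a distribution mismatch coefficient, or a
non-degenerate Fisher matrix \cite{akl,liu,yuan}. Recent single-loop analyses reach
$\eps^{-2}$ sample complexity in finite problems \cite{hamza}. Optimistic
actor-critic methods explore, but their critic must also represent values that
include bonuses \cite{pcpg,tan}. For $H=1$, our model is a semiparametric
contextual bandit \cite{semi}.

Two stronger conditions have been studied without coverage. The first is
linearity of $Q^\pi$ for all policies. Weisz, Gy\"orgy and Szepesv\'ari
\cite{weisz} obtained polynomial sample complexity with an inefficient algorithm.
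Efficient algorithms have been given using a simulator \cite{yin}, a
classification oracle \cite{mhammedi}, or deterministic transitions \cite{ke}. The
second condition is linear Bellman completeness \cite{zanette}. Golowich and
Moitra \cite{gm1} gave an efficient algorithm for few actions. Fan \cite{fan}
recently handled any finite action set, building linear exploration rewards by
policy search. Each condition implies a case of our compatibility assumption
(\S\ref{sec:app}), and on these special cases the cited sample bounds are much
smaller than ours. At the other extreme, linearity of $Q^\star$ alone does not
allow polynomial sample complexity \cite{wwk}.

We use several known ideas. Admissible functions, and the device of comparing two
policies that differ at one step, come from \cite{weisz}. Gaussian perturbation of
greedy policies is used in \cite{gm2}, and the associated smoothing calculus in
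\cite{abernethy}. The actor update is policy search by dynamic programming
\cite{psdp}, and policy covers built from mean features appear in \cite{vox}.
Backward prediction was used to decode latent states in \cite{du}. Our calibration
loop is the boosting procedure for multicalibration \cite{hebert,gopalan}. The
steps we believe to be new are Lemmas~\ref{lem:sampler} and~\ref{lem:cal} and
their use for exploration.

\paragraph{Notations} We write $\|\cdot\|$ for the Euclidean norm (Frobenius for
matrices) and $\|x\|_\Lambda^2=x^\top\Lambda x$. Expectation under a policy $\pi$
is $\E^\pi$. The spread of a vector $w$ at a state $s$ is
$\osc_w(s)=\max_{a,a'}\ip{w}{\phi(s,a)-\phi(s,a')}$, which is a seminorm in $w$.

\section{Exploratory Actor-Critic Algorithm for \eqref{eq:bilevel}}\label{sec:alg}
The state space consists of disjoint countable layers $S_1,\dots,S_H$. The action
set $\cA$ has $A\ge2$ elements. Rewards lie in $[0,1/H]$, so all values lie in
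$[0,1]$. Every episode starts from an unknown initial distribution. At a state $s$
the learner sees the features $\phi(s,a)$, $a\in\cA$, which satisfy
$\|\phi(s,a)\|\le1$. It then chooses an action and sees the reward.

Let $D_h$ be the span of the differences $\phi(s,a)-\phi(s,a')$ with $s\in S_h$.
A function $q$ on $S_h\times\cA$ has \emph{slope} $w\in D_h$ if
$q(s,a)-\ip{w}{\phi(s,a)}$ does not depend on $a$. The slope is unique when it
exists. Thus $Q_h^\pi$ has a slope exactly when the advantage of $\pi$ is linear
in the centered features.

The \emph{greedy rule} with parameter $(\theta,\beta)\in\R^d\times\R^{\cA}$ chooses
uniformly among the actions that maximize the score
$\ip{\theta}{\phi(s,a)}+\beta_a$. Its mean feature is $m_{\theta,\beta}(s)$, and
$m_\theta=m_{\theta,0}$. A parameter is \emph{generic} if two actions at a state
have equal scores only when they have equal features and equal intercepts. By
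countability, $(\theta,0)$ is generic for almost every $\theta$. We consider two
actors:
\[
\text{Case I: }\beta\in\R^{\cA}\text{ is free},\qquad\qquad
\text{Case II: }\beta=0 .
\]
Let $\Pi$ be the set of policies that use, at each step, a greedy rule with a
generic parameter of the given case. The parameter may change with the step.

\begin{assumption}\label{ass:comp}
For every $\pi\in\Pi$ and every $h$, the function $Q_h^\pi$ has a slope.
\end{assumption}
\begin{assumption}\label{ass:scale}
For a known $B\ge1$, we have $\|w\|\le B\sup_{s\in S_h}\osc_w(s)$ for all $h$ and
$w\in D_h$.
\end{assumption}
Assumption~\ref{ass:scale} is a normalization, analogous to the one in \cite{gm1}.
It involves only the feature map, and says nothing about which states are visited.
By John's theorem, recentering the features and changing coordinates always gives
$B\le\sqrt d$.

Let $W_h$ be the span of the slopes of $Q_h^\pi$, $\pi\in\Pi$. The learner does not
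know this subspace. A bounded function $F:S_h\to\R$ is \emph{admissible} if, for
all $t<h$ and $\pi\in\Pi$, its \emph{backup}
\[
(s,a)\mapsto\E^\pi[F(s_h)\mid s_t=s,\ a_t=a]
\]
has a slope in $W_t$. The critic is therefore well specified for admissible
rewards. To build such rewards, we draw at a state $s$ a random \emph{comparison
vector} $e$, with $\|e\|\le1$, as follows.
\begin{itemize}
\item[I.] Draw $a,a'$ independently and uniformly, and set
$e=(\phi(s,a)-\phi(s,a'))/2$.
\item[II.] Draw $\gamma_0,\gamma_1\sim N(0,I)$ independently, and put
$\theta(\eta)=(1-\eta)\gamma_0+\eta\gamma_1$. On $[0,1]$, the map
$\eta\mapsto m_{\theta(\eta)}(s)$ has at most $A-1$ jumps. For each jump $z$, set
$e=z/\|z\|$ with probability $\|z\|/(2A)$. With the remaining probability set
$e=0$.
\end{itemize}
Put $p=2$ in Case I and $p=2\min\{A,d\}+2$ in Case II.

\begin{Lemma}\label{lem:sampler}
Under Assumption~\ref{ass:comp}, let $w\in W_h$ with $\|w\|\le1$.
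\begin{enumerate}
\item[(a)] For every bounded Borel function $\psi$, the function
$s\mapsto\E[\ip we^2\psi(e)\mid s]$ is admissible.
\item[(b)] For all $s\in S_h$, we have
$A^{-2}(\osc_w(s)/24)^p\le\E[\ip we^2\mid s]\le\osc_w(s)$.
\end{enumerate}
\end{Lemma}
The proof is in \S\ref{pf:sampler}. Part (a) allows an arbitrary factor $\psi$,
although $\Pi$ is only a finite-dimensional family. We will take $\psi$ to be a
predictor learned from data. The algorithm has the following components, whose
parameters are listed in Table~\ref{tab:const}.

\paragraph{Contrasts} A \emph{roll-in} to step $t$ is a policy for the steps before
$t$. For each $t$ we keep a list of \emph{contrasts} $(\pi_j,\theta_j)$,
$j=1,\dots,n_t$, where $\pi_j$ is a roll-in to $t$. The policy $\pi_j^\pm$ follows
$\pi_j$ and then plays the greedy rule $(\pm\theta_j,0)$ at step $t$. We store an
estimate $\hat f_j$ of
$f_j=\E^{\pi_j}[m_{\theta_j}(s_t)-m_{-\theta_j}(s_t)]$, and set
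\[
\Lambda_t=\lambda I+\sum_{j}\hat f_j\hat f_j^\top .
\]
If $q$ has slope $w$, the state-dependent part of $q$ cancels in a contrast:
\begin{equation}\label{eq:contrast}
\E^{\pi_j^+}q(s_t,a_t)-\E^{\pi_j^-}q(s_t,a_t)=\ip{w}{f_j}.
\end{equation}

\paragraph{Smoothed Rules} The \emph{smoothed rule with center $\theta$} at step $t$
draws a fresh $g\sim N(0,\sigma^2\Lambda_t^{-1})$ and plays the greedy rule
$(\theta+g,0)$. Its mean feature is $\tm_\theta(s)=\E\,m_{\theta+g}(s)$. The default
policy $\pi^0$ uses center $0$ at every step. The \emph{basic roll-ins} to step $t$
are $\pi^0$ and, for each contrast at a step $i<t$, the two policies $\pi_j^\pm$
followed by $\pi^0$.

\paragraph{{\sf Test}$(\pi,t)$} For each column $\theta$ of $\Lambda_t^{-1/2}$,
estimate $f=\E^\pi[m_\theta(s_t)-m_{-\theta}(s_t)]$. If
$\|\hat f\|_{\Lambda_t^{-1}}>1$, append $(\pi,\theta)$ and $\hat f$ to the list of
step $t$ and abort the current round. If no column does this, the test
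\emph{passes}.

\paragraph{{\sf Search}} The objective is either the true return, or the terminal
reward
\[
F_v(s_i)=\ip{v}{\tm_v(s_i)-\tm_0(s_i)}
\]
for a step $i$ and a vector $v$ with $\|v\|\le R$. In the second case we use the
unbiased sample $\ip{v}{m_{v+g}(s_i)-m_g(s_i)}$, which lies in $[0,2R]$. Go
backward over $t=H,\dots,1$ in the first case and $t=i-1,\dots,1$ in the second.
At step $t$, run each $\pi_j^\pm$ followed by the rules already chosen. Let
$\hat y_j$ be the estimated difference between the two expected payoffs from step
$t$ on. The critic computes
\[
\hat w_t=\Lambda_t^{-1}\sum_j\hat f_j\hat y_j,
\]
and the actor adopts the smoothed rule with center $L\hat w_t$.

\paragraph{{\sf Calibrate}$(i,t)$} For $i<t$, the \emph{$(i,t)$-experiment} draws a
uniform contrast $j$ of step $i$ and a uniform sign $\varsigma$. It runs
$\pi_j^\varsigma$ followed by $\pi^0$ and draws a comparison vector $e$ at $s_t$.
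The label is $\zeta=\varsigma\Lambda_i^{-1/2}\hat f_j$, so $\|\zeta\|\le1$. We learn
a predictor $\mu(e)$ of $\zeta$ with values in the unit ball. Given $\mu$, let
$\nu(e)$ be the unit vector along $\Lambda_i^{-1/2}\mu(e)$, or $0$ if $\mu(e)=0$.
Define
\[
\chi(e)=\tfrac1{\sqrt3}\,e\otimes e\otimes\big(1,\mu(e),\nu(e)\big),\qquad
C=\E\big[(\zeta-\mu(e))\chi(e)^\top\big].
\]
Start from $\mu=0$ and repeat the following at most $\xi^{-2}$ times. Estimate $C$,
and stop if $\|\hat C\|\le3\xi$. Otherwise replace $\mu(e)$ by the projection of
$\mu(e)+\hat C\chi(e)$ onto the unit ball. The predictor is stored as its list of
updates.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\begin{center}{\bf Algorithm 1. Exploratory Actor-Critic ({\sf EAC})}\end{center}
{\bf S0)} Give each step one contrast, with any roll-in and $\theta_1=\hat f_1=0$.

\smallskip
{\bf S1)} Repeat the following round until it is completed without being aborted.

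\quad(a) Run {\sf Test}$(\pi,t)$ for every $t$ and every basic roll-in $\pi$ to $t$.

\quad(b) For every pair $i<t$, compute $\mu$ by {\sf Calibrate}$(i,t)$ and draw $K$
fresh vectors $e$ from the $(i,t)$-experiment. For each of them put
$v=\Lambda_i^{-1/2}\mu(e)$. If $\|v\|\le R$, compute a roll-in $\pi$ by {\sf Search}
for $F_v$ and run {\sf Test}$(\pi,i)$.

\smallskip
{\bf S2)} Return the result of {\sf Search} for the true return.
\end{minipage}}
\end{center}

\subsection{Applications}\label{sec:app}
\paragraph{Linear Action Values} If $Q^\pi$ is linear for all policies, then
Assumption~\ref{ass:comp} holds in Case I. It also holds if only the advantages of
all policies are linear.

\paragraph{Linear Bellman Completeness} Suppose that the rewards and the one-step
backups of $\max_a\ip{\theta}{\phi(\cdot,a)}$ are linear for all $\theta$.
Differentiating at a generic $\theta$ shows that the one-step backup of
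$\ip w{m_\theta}$ is linear for every $w$. Backward induction then gives
Assumption~\ref{ass:comp} in Case II; see also \cite{gm2}.

\paragraph{Problems Outside Both Classes} Take $H=A=d=2$ and distinct unit vectors
$x_1,\dots,x_n$ in the open positive quadrant. The $k$th state of $S_1$ has zero
features and rewards, and both actions lead to the $k$th state of $S_2$. There the
features are $\pm x_k$ and the reward is $(1+\phi_1)/4$, where $\phi_1$ is the first
coordinate of the chosen feature. Every $Q_h^\pi$ has a slope. As $\theta$ rotates,
the greedy action flips at one state at a time. Hence the functions $Q_1^\pi$,
$\pi\in\Pi$, span a space of dimension $n$, and no feature map of smaller dimension
makes them linear. More generally, uncontrolled layers with arbitrary dynamics and
rewards can be placed before any compatible problem.

\section{Main Results}\label{sec:main}
Fix $\eps\in(0,1]$ and $\delta\in(0,1/2]$, and let $J^\star$ be the optimal return
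over all policies. We count operations on real numbers, with random sampling and
matrix square roots as primitives. Table~\ref{tab:const} expresses the parameters
through a single number $\Gamma$. The numerical inequalities below use only
\begin{equation}\label{eq:Gamma}
\Gamma\ge10^8(dHAB/\eps)^4,\qquad \Gamma\ge A^2(96H^2B/\eps)^p .
\end{equation}

\begin{table}[h]
\centering\small
\caption{Constants of the algorithm and of its analysis.}\label{tab:const}
\smallskip
\begin{tabular}{lll}
\toprule
Constant & Value & Role\\
\midrule
$\Gamma$ & $\lceil(100\,dHAB/\eps)^{2p}\rceil$ & bound on the length of a list\\
$L$ & $4H/\eps$ & scale of the actor update\\
$\sigma$ & $\Gamma^{-5}$ & smoothing level\\
$R$ & $\Gamma^{9}$ & norm bound for exploration rewards\\
$K$ & $\lceil\Gamma^9\ln(2/\delta)\rceil$ & candidate rewards per pair of steps\\
$\tau$ & $\Gamma^{-30}$ & tolerated distance from $W_i$ (analysis only)\\
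$\lambda,\ \xi$ & $\Gamma^{-140}$ & ridge parameter, estimation accuracy\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Estimation Error} Each expectation is estimated by an average of fresh
samples. By the bounded differences inequality, $O(\xi^{-2}\log(1/\delta'))$ samples
estimate the mean of a random vector of norm at most $M$ within $M\xi/2$, with
probability at least $1-\delta'$. The algorithm makes at most
$T=\Gamma^{O(1)}\log(1/\delta)$ estimates, as shown in \S\ref{sec:ana}. We take
$\delta'=\delta/(2T)$. The event $\cE$ that all estimates have this accuracy then has
probability at least $1-\delta/2$. On $\cE$, we have $\|\hat f_j-f_j\|\le\xi$ and
$\|\hat C-C\|\le\xi$.

\subsection{Actor with Intercepts}
\begin{Theorem}\label{th:I}
Under Assumptions~\ref{ass:comp} and~\ref{ass:scale} in Case I, with probability at
least $1-\delta$, {\sf EAC} returns a policy $\hat\pi$ with
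$J(\hat\pi)\ge J^\star-\eps$. The numbers of episodes and of operations are at most
\[
(dHAB/\eps)^{O(1)}\log^2(1/\delta).
\]
\end{Theorem}
The bound does not depend on the number of states, on visitation probabilities, or
on the spectrum of the Fisher matrix. The algorithm never uses the intercepts.
They enter only through the assumption, in the proof of Lemma~\ref{lem:sampler}.

\subsection{Actor without Intercepts}
\begin{Theorem}\label{th:II}
Under Assumptions~\ref{ass:comp} and~\ref{ass:scale} in Case II, the same guarantee
holds with at most
\[
(dHAB/\eps)^{O(\min\{A,d\})}\log^2(1/\delta)
\]
episodes and operations.
\end{Theorem}
Here the critic is assumed to be correct only on policies that are greedy for a
linear function of its own features, as in least-squares policy iteration. The
larger exponent comes solely from Lemma~\ref{lem:sampler}(b): without intercepts,
an action may be greedy only on a very narrow cone of parameters.

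\subsection{Convergence Analysis}\label{sec:ana}
We prove the two theorems together, under their assumptions. We first fix a
comparator. By Lemma~\ref{lem:closure}, $Q_h^\star$ has a slope $w_h^\star\in W_h$,
and $\osc_{w_h^\star}\le1$. Within a round, let $\pi^\circ$ use the smoothed rule
with center $w_h^\star$ at each step $h$. Define
\[
\ell_h(s)=\ip{w_h^\star}{m_{w_h^\star}(s)-\tm_{w_h^\star}(s)}\in[0,1],\qquad
f_h^\circ=\E^{\pi^\circ}\big[\tm_{w_h^\star}(s_h)-\tm_0(s_h)\big].
\]
The function $\ell_h$ is admissible by Lemma~\ref{lem:closure}. The performance
difference identity \cite{kl} gives
\begin{equation}\label{eq:pdl}
J^\star-J(\pi^\circ)=\sum_h\E^{\pi^\circ}\ell_h(s_h).
\end{equation}
The first lemma bounds the number of rounds and interprets a passed test.

\begin{Lemma}\label{lem:test}
Every list has fewer than $\Gamma$ entries. On $\cE$, if {\sf Test}$(\pi,t)$ passes,
then $\E^\pi\osc_w(s_t)\le2d\|w\|_{\Lambda_t}$ for all $w\in\R^d$.
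\end{Lemma}

The second lemma shows that {\sf Search} competes with $\pi^\circ$ however poor the
current data are. The reason is that the smoothing noise is large in exactly those
directions in which the critic is inaccurate.

\begin{Lemma}\label{lem:search}
On $\cE$, the output $\hat\pi$ of {\sf Search} has the following properties.
\begin{enumerate}
\item[(a)] For the true return, $J(\hat\pi)\ge J(\pi^\circ)-\eps/2$.
\item[(b)] For the reward $F_v$ at step $i$, if $\|v\|\le R$ and
$\|v-w\|_{\Lambda_i}\le\tau$ for some $w\in W_i$, then
$\E^{\hat\pi}F_v(s_i)\ge\E^{\pi^\circ}F_v(s_i)-\eps/2$.
\end{enumerate}
\end{Lemma}

The third lemma traces a gap between $\pi^\circ$ and the data back to an earlier
step.

\begin{Lemma}\label{lem:transfer}
Let $F:S_h\to[0,1]$ be admissible. Suppose that $\E^\pi F(s_h)\le M$ for all basic
roll-ins $\pi$ to $h$, and that $\E^{\pi^\circ}F(s_h)\ge\alpha\ge2M>0$. Then $h>1$.
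Let $w_t\in W_t$ be the slope of the backup of $F$ to step $t$ under $\pi^0$, and
let $t<h$ maximize $\ip{w_t}{f_t^\circ}$. On $\cE$,
\[
\|w_t\|\le B,\qquad \ip{w_t}{f_t^\circ}\ge\frac{\alpha}{2H},\qquad
\|w_t\|_{\Lambda_t}\le B\sqrt\lambda+\sqrt\Gamma\,(M+B\xi).
\]
\end{Lemma}

The last lemma is the central one. It says that the predictions $\mu(e)$, weighted
by $\ip we^2$, lie almost in $\Lambda_i^{1/2}W_i$. The learner knows neither $w$ nor
$W_i$, but one predictor serves all $w$ at once.

\begin{Lemma}\label{lem:cal}
Let $\mu=\mu(e)$ be the output of {\sf Calibrate}$(i,t)$, and write
$\Lambda=\Lambda_i$ and $n=n_i$. Let $w\in W_t$ with $\|w\|\le1$, and put
$u=\ip we^2$. Let $w'$ be the slope of the backup of $\E[u\mid s_t]$ to step $i$
under $\pi^0$. Let $\mathsf P$ be the orthogonal projector onto
$(\Lambda^{1/2}W_i)^\perp$. On $\cE$, expectations in the $(i,t)$-experiment satisfy
\[
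\big\|2n\,\E[u\mu]-\Lambda^{1/2}w'\big\|\le3B\sqrt\lambda,\qquad
\E\big[u\|\mathsf P\mu\|^2\big]\le2dB\sqrt\lambda,\qquad
\E\big[u\|\Lambda^{-1/2}\mu\|\big]\le3dB .
\]
\end{Lemma}

\paragraph{Proof of Theorems~\ref{th:I} and~\ref{th:II}}
\emph{Cost.} Each aborted round lengthens a list, so there are at most $H\Gamma$
rounds by Lemma~\ref{lem:test}. A round has at most $H(1+2H\Gamma)$ basic roll-ins,
$H^2$ calibrations, and $H^2K$ searches and further tests. Hence
$T=\Gamma^{O(1)}\log(1/\delta)$ bounds the number of estimates. Every policy is a
list of at most $H$ rules, and evaluating $\mu$ replays at most $\xi^{-2}$ updates.
The total cost is $\Gamma^{O(1)}\log^2(1/\delta)$, as claimed.

For correctness, work on $\cE$ and consider the last round, in which all tests
pass. By Lemma~\ref{lem:search}(a), it suffices to show that
$J^\star-J(\pi^\circ)\le\eps/2$. Suppose that this fails.

\emph{Step 1: a direction that the data miss.} Let $h$ maximize
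$\E^{\pi^\circ}\ell_h$. By \eqref{eq:pdl}, this maximum is at least $\eps/(2H)$. By
Lemma~\ref{lem:smooth}(d) and Lemma~\ref{lem:test}, every basic roll-in $\pi$ to $h$
satisfies
\[
\E^\pi\ell_h\le2d\,\E\|g\|_{\Lambda_h}\le2d^{3/2}\sigma .
\]
Apply Lemma~\ref{lem:transfer} to $\ell_h$, and divide the resulting slope by $B$.
We obtain $t<h$ and $w\in W_t$ with
\[
\|w\|\le1,\qquad \ip{w}{f_t^\circ}\ge\frac{\eps}{4H^2B},\qquad
\|w\|_{\Lambda_t}\le4d^{3/2}\sqrt\Gamma\,\sigma .
\]

\emph{Step 2: a quadratic reward.} Let $u=\ip we^2$ and $F(s)=\E[u\mid s]$ for
$s\in S_t$. The function $F$ is admissible by Lemma~\ref{lem:sampler}(a). Since
$\E^{\pi^\circ}\osc_w(s_t)\ge\ip{w}{f_t^\circ}$, Lemma~\ref{lem:sampler}(b), Jensen's
inequality and \eqref{eq:Gamma} give $\E^{\pi^\circ}F\ge1/\Gamma$. For basic
roll-ins, Lemmas~\ref{lem:sampler}(b) and~\ref{lem:test} give
\[
\E^\pi F\le M:=8d^{5/2}\sqrt\Gamma\,\sigma .
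\]
Apply Lemma~\ref{lem:transfer} to $F$. We obtain $i<t$ such that the slope $w'$ of
the backup of $F$ to step $i$ satisfies $\ip{w'}{f_i^\circ}\ge1/(2H\Gamma)$.

\emph{Step 3: a useful candidate.} Use the notation of Lemma~\ref{lem:cal}, and put
$z=\Lambda^{-1/2}f_i^\circ$. Lemma~\ref{lem:smooth}(b) gives $\|z\|\le1/\sigma$. The
first bound of Lemma~\ref{lem:cal} yields
\begin{equation}\label{eq:signal}
\E[u\ip\mu z]\ge\frac1{2n}\Big(\frac1{2H\Gamma}-\frac{3B\sqrt\lambda}{\sigma}\Big)
\ge\frac1{8H\Gamma^2}\ge4\Gamma^{-3}.
\end{equation}
Call $e$ \emph{good} if
\[
\ip{\mu(e)}{z}\ge4d,\qquad \|\Lambda^{-1/2}\mu(e)\|\le R,\qquad
\|\mathsf P\mu(e)\|\le\tau .
\]
The experiment is a mixture of basic roll-ins, so $\E u\le M$. Also
$|\ip\mu z|\le1/\sigma$. We now use Markov's inequality with the last two bounds of
Lemma~\ref{lem:cal}. Assign each $e$ that is not good to the first condition it
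violates. The three classes contribute to the left side of \eqref{eq:signal} at most
\[
4dM,\qquad \frac{3dB}{R\sigma},\qquad \frac{2dB\sqrt\lambda}{\tau^2\sigma},
\]
respectively. Each of these is at most $\Gamma^{-3}$. The good vectors therefore
contribute at least $\Gamma^{-3}$. Since $u\le1$, they have probability at least
$\sigma\Gamma^{-3}=\Gamma^{-8}$.

In any round, the maximizing choices $h,t,i$ and the vectors $w,z$ are determined
by the lists at the start of that round, with ties broken by smallest index. The
good set is thus fixed before the $K$ vectors are drawn. Whenever its probability
is at least $\Gamma^{-8}$, all $K$ draws miss it with conditional probability at
most $(\delta/2)^\Gamma$. Over all rounds, this has probability at most
$H\Gamma(\delta/2)^\Gamma\le\delta/2$. Outside this event, the last round draws a good
vector $e$.

\emph{Step 4: contradiction.} For a good $e$, let $v=\Lambda^{-1/2}\mu(e)$. Then
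$\|v\|\le R$, $\|v\|_\Lambda\le1$ and $\ip{v}{f_i^\circ}\ge4d$. The vector
$\Lambda^{-1/2}(I-\mathsf P)\mu(e)$ lies in $W_i$, and its $\Lambda$-distance from $v$
is at most $\tau$. Lemma~\ref{lem:smooth}(c) gives
$\ip{v}{\tm_{w_i^\star}-\tm_v}\le1$, so
\[
\E^{\pi^\circ}F_v\ge\ip{v}{f_i^\circ}-1\ge4d-1 .
\]
By Lemma~\ref{lem:search}(b), the roll-in $\pi$ computed for $F_v$ satisfies
$\E^\pi F_v\ge4d-3/2>2d$. However, $F_v\le\osc_v$ and {\sf Test}$(\pi,i)$ passed.
Lemma~\ref{lem:test} then gives $\E^\pi F_v\le2d$, a contradiction. The two failure
probabilities sum to at most $\delta$. \qed

\section{Application to Natural Actor-Critic}\label{sec:nac}
Natural actor-critic with a linear critic produces log-linear policies. Consider
the softmax layer
\begin{equation}\label{eq:softmax}
\pi_x(a\mid s)\propto\exp\big(\ip{\theta_h}{\phi(s,a)}+\beta_{h,a}\big),\qquad
s\in S_h,\quad x=(\theta_h,\beta_h)_{h\le H}.
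\end{equation}
The intercepts can be read as the logarithm of a state-independent initial policy.
If $\phi$ contains action indicators, they add nothing to the class.

\begin{Corollary}\label{cor:nac}
Suppose that every state is reachable and that Assumption~\ref{ass:scale} holds. If
the inner problem in \eqref{eq:bilevel} has optimal value zero for all $h$ and all
policies \eqref{eq:softmax}, then the conclusion of Theorem~\ref{th:I} holds. If it
has optimal value zero only for those with $\beta=0$, then the conclusion of
Theorem~\ref{th:II} holds.
\end{Corollary}
\begin{proof}
A softmax policy gives positive probability to every state-action pair. A zero
residual therefore means that $Q_h^{\pi_x}$ has a slope. For a generic $x$, the
policy $\pi_{cx}$ converges pointwise to the greedy policy as $c\to\infty$. By
dominated convergence, its action values converge as well. Having a slope is
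preserved by pointwise limits (Lemma~\ref{lem:closure}(a)), so
Assumption~\ref{ass:comp} holds.
\end{proof}
In the episodic setting, this removes the excitation and concentrability
conditions of \cite{hong} and weakens the linearity condition. It is a statement
about {\sf EAC}. It does not assert that the unmodified two-timescale iteration
explores.

\section{Conclusion}
A critic that represents the advantages of a linear actor's policies is enough for
polynomial-time reinforcement learning, provided that the actor has intercepts or
the number of actions is fixed. Coverage can be produced by the algorithm instead
of being assumed. We have not settled whether Theorem~\ref{th:II} can be made
polynomial in both $A$ and $d$. Approximate compatibility is also open, since
Lemma~\ref{lem:sampler} takes limits that need exact equalities. Other open
questions are the discounted case with stationary actors and the optimal
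dependence on $\eps$.

\appendix
\section{Omitted Proofs of Theorems~\ref{th:I} and~\ref{th:II}}

\subsection{Proof of Lemma~\ref{lem:sampler}}\label{pf:sampler}
Let $Z$ be the countable set of all feature differences at step $h$. We use
Lemma~\ref{lem:closure}(b) and (c) throughout.

\emph{Case I.} Choose $\theta$ with $\|\theta\|\le1$ such that
$z\mapsto\ip\theta z$ is injective on $Z$. Almost every $\theta$ in the unit ball has
this property. Fix $a\ne a'$ and write $\Delta(s)=\phi(s,a)-\phi(s,a')$. Let
$\beta(\eta)$ have entries $-\eta$ at $a$, $0$ at $a'$, and $-3$ elsewhere. The
parameter $(\theta,\beta(\eta))$ is generic for all but countably many $\eta$. Its
greedy rule plays $a$ if $\ip\theta{\Delta(s)}>\eta$, and $a'$ if
$\ip\theta{\Delta(s)}<\eta$.

Fix $z\in Z$. Let $\eta\uparrow\ip\theta z$ and $\eta'\downarrow\ip\theta z$ along
generic values. Then
\[
\ip{w}{m_{\theta,\beta(\eta)}(s)-m_{\theta,\beta(\eta')}(s)}\ \longrightarrow\
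\ip wz\,\mathbf 1\{\Delta(s)=z\}
\]
boundedly, so the limit is admissible. Multiply it by $\ip wz\psi(z/2)/4$ and sum
over $z\in Z$. The partial sums are uniformly bounded, so the sum is admissible.
Averaging over $(a,a')$ proves (a).

For (b), we have $\ip we^2\le|\ip we|\le\osc_w(s)$. A pair that attains
$\osc_w(s)$ is drawn with probability at least $A^{-2}$, which gives the lower
bound.

\emph{Case II.} For non-parallel $z,z'\in Z\setminus\{0\}$, almost surely
\[
\ip{\gamma_0}{z}\ip{\gamma_1}{z'}\ne\ip{\gamma_0}{z'}\ip{\gamma_1}{z}.
\]
Fix $\gamma_0,\gamma_1$ that are generic and satisfy this for all such pairs. Then
$\theta(\eta)$ is generic for all but countably many $\eta$. At each exceptional
$\eta$, the vectors of $Z$ orthogonal to $\theta(\eta)$ lie on one line.

Let $z_\eta(s)$ be the jump of $m_{\theta(\cdot)}(s)$ at $\eta$. If it is nonzero,
it lies on that line and has positive inner product with $\gamma_1-\gamma_0$. Hence
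$z_\eta(s)=\|z_\eta(s)\|\,e_\eta$ for a unit vector $e_\eta$ that does not depend on
$s$. Taking limits along generic values from both sides shows that
\[
s\mapsto\ip{w}{z_\eta(s)}=\|z_\eta(s)\|\ip{w}{e_\eta}
\]
is admissible. Multiply by $\ip{w}{e_\eta}\psi(e_\eta)/(2A)$ and sum over the
exceptional $\eta\in(0,1)$. Each state has fewer than $A$ jumps, so the partial sums
are uniformly bounded. Averaging over $\gamma_0,\gamma_1$ proves (a).

For (b), condition on $\gamma_0,\gamma_1$. Then the mean of $\ip we^2$ is
$(2A)^{-1}\sum_z\ip wz^2/\|z\|$, where $z$ runs over the jumps at $s$. Each term of
the sum is at most $|\ip wz|\le\osc_w(s)$, which gives the upper bound. The jumps
sum to $m_{\gamma_1}-m_{\gamma_0}$, and $\sum_z\|z\|\le2A$. The Cauchy--Schwarz
inequality therefore gives
\begin{equation}\label{eq:cs}
\E[\ip we^2\mid s]\ge\frac{\E\ip{w}{m_{\gamma_1}(s)-m_{\gamma_0}(s)}^2}{4A^2}.
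\end{equation}
By homogeneity it suffices to treat $\|w\|=1$ and $\omega:=\osc_w(s)>0$. The span
of $w$ and the feature differences at $s$ has dimension $k\le\min\{A,d\}$. The
vector $m_\gamma(s)$ depends only on the normalized projection $\hat\gamma$ of
$\gamma$ onto this span, which is uniform on its unit sphere. That sphere is covered
by at most $(24/\omega)^k$ balls of radius $\omega/8$ centered on it. Hence
$\|\hat\gamma_1-w\|\le\omega/8$ has probability at least $(\omega/24)^k$. On this
event,
\[
\ip{w}{m_{\gamma_1}}\ge\max_a\ip{w}{\phi(s,a)}-\omega/4 .
\]
The same argument applies independently to $\gamma_0$ and $-w$. Thus the inner
product in \eqref{eq:cs} is at least $\omega/2$ with probability at least
$(\omega/24)^{2k}$. This proves the lower bound. \qed

\subsection{Proof of Lemma~\ref{lem:test}}
Appending a contrast multiplies $\det\Lambda_t$ by
$1+\|\hat f\|^2_{\Lambda_t^{-1}}>2$. Since $\|\hat f_j\|\le2$, a list of length
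$\Gamma$ would satisfy
\[
2^{\Gamma-1}\le(1+4\Gamma/\lambda)^d\le\Gamma^{142d}.
\]
This contradicts \eqref{eq:Gamma}.

If the test passes, each column $\theta$ of $\Lambda_t^{-1/2}$ satisfies
$\E^\pi\osc_\theta(s_t)=\ip\theta f\le1+\xi/\sqrt\lambda\le2$. Any $w$ is a
combination of these columns with coefficient vector $\Lambda_t^{1/2}w$. Hence
$\E^\pi\osc_w(s_t)\le2\|\Lambda_t^{1/2}w\|_1\le2d\|w\|_{\Lambda_t}$. \qed

\subsection{Proof of Lemma~\ref{lem:search}}
For (b), put $G=\ip{w}{\tm_v-\tm_0}$. This function is admissible by
Lemma~\ref{lem:closure}. Lemma~\ref{lem:smooth}(b) gives
\[
\|F_v-G\|_\infty\le2R\tau/\sigma=2\Gamma^{-16}.
\]
Let $q_t$ be the backup of $G$ to step $t$ under $\hat\pi$. For (a), let
$q_t=Q_t^{\hat\pi}$ instead. In both cases $q_t$ depends only on the rules chosen
before step $t$ is processed, and it has a slope $w_t$. Its values lie in an interval
of length $3R$. So $\osc_{w_t}\le3R$, and $\|w_t\|\le3BR$ by
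Assumption~\ref{ass:scale}. By \eqref{eq:contrast}, on $\cE$,
\[
|\hat y_j-\ip{w_t}{\hat f_j}|\le4\Gamma^{-16}+2R\xi+3BR\xi .
\]
Lemma~\ref{lem:ridge} now gives $\|\hat w_t-w_t\|_{\Lambda_t}\le\Gamma^{-15}$. By
Lemma~\ref{lem:smooth}(c) and (a), at every state of $S_t$,
\[
\ip{w_t}{\tm_{w_t^\star}-\tm_{L\hat w_t}}
=\ip{w_t}{\tm_{w_t^\star}-\tm_{Lw_t}}+\ip{w_t}{\tm_{Lw_t}-\tm_{L\hat w_t}}
\le\frac1L+\frac{3RL\,\Gamma^{-15}}{\sigma}=\frac1L+\frac{3L}{\Gamma}.
\]
Switch from $\pi^\circ$ to $\hat\pi$ one step at a time. This shows that the
difference of their payoffs (for $G$, or for the true return) equals the sum over
$t$ of the expectations under $\pi^\circ$ of the left side. The loss is therefore at
most $H/L+3HL/\Gamma+4\Gamma^{-16}\le\eps/2$, where the last term accounts for
$F_v-G$. \qed

\subsection{Proof of Lemma~\ref{lem:transfer}}
Switching from $\pi^\circ$ to $\pi^0$ one step at a time gives
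\[
\sum_{t<h}\ip{w_t}{f_t^\circ}=\E^{\pi^\circ}F-\E^{\pi^0}F\ge\alpha/2 .
\]
So $h>1$, and the largest term is at least $\alpha/(2H)$. The backups take values in
$[0,1]$, so $\|w_t\|\le B$. By \eqref{eq:contrast}, $\ip{w_t}{f_j}$ is the difference
of the means of $F$ under two basic roll-ins. Hence
$|\ip{w_t}{\hat f_j}|\le M+B\xi$. Finally,
$\|w_t\|^2_{\Lambda_t}=\lambda\|w_t\|^2+\sum_j\ip{w_t}{\hat f_j}^2$. \qed

\subsection{Proof of Lemma~\ref{lem:cal}}
We first show that the loop stops with $\|C\|\le4\xi$. The label lies in the unit
ball and $\|\chi\|\le1$. So an update from $\mu$ to $\mu^+$ satisfies
\[
\E\|\zeta-\mu^+\|^2-\E\|\zeta-\mu\|^2\le-2\ip{C}{\hat C}+\|\hat C\|^2
=\|C-\hat C\|^2-\|C\|^2\le-3\xi^2,
\]
because an update is made only if $\|\hat C\|>3\xi$. The initial loss is at most $1$.
The loop therefore stops before its limit, with $\|\hat C\|\le3\xi$ and
$\|C\|\le4\xi$.

Let $\psi(e)$ be any coordinate of the final vector $(1,\mu(e),\nu(e))$. Apply $C$ to
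the tensor product of $w\otimes w$ with the corresponding basis vector. This gives
\begin{equation}\label{eq:calib}
\|\E[(\zeta-\mu)\,u\,\psi]\|\le4\sqrt3\,\xi\le7\xi .
\end{equation}
By Lemma~\ref{lem:sampler}(a), the function $\E[u\psi\mid s_t]$ is admissible, and it
is bounded by $1$. Its backup to step $i$ under $\pi^0$ thus has a slope
$w_\psi\in W_i$ with $\|w_\psi\|\le2B$. By \eqref{eq:contrast},
\[
2n\,\E[\zeta u\psi]=\Lambda^{-1/2}\sum_j\hat f_j\ip{w_\psi}{f_j}.
\]
By Lemma~\ref{lem:ridge}, this vector is within $2B\sqrt\lambda+2B\sqrt\Gamma\,\xi$ of
$\Lambda^{1/2}w_\psi$. Combining with \eqref{eq:calib} gives
\begin{equation}\label{eq:key}
\big\|2n\,\E[\mu u\psi]-\Lambda^{1/2}w_\psi\big\|
\le2B\sqrt\lambda+2B\sqrt\Gamma\,\xi+14\Gamma\xi\le3B\sqrt\lambda .
\end{equation}

The choice $\psi=1$ is the first claim. For the second, take $\psi=\mu_l$. Since
$\mathsf P\Lambda^{1/2}w_\psi=0$,
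\[
\E[u\|\mathsf P\mu\|^2]=\sum_{l=1}^d\big(\mathsf P\,\E[\mu u\mu_l]\big)_l
\le\frac{3dB\sqrt\lambda}{2n}.
\]
For the third, take $\psi=\nu_l$ and multiply \eqref{eq:key} by $\Lambda^{-1/2}$,
whose operator norm is at most $\lambda^{-1/2}$. This yields
\[
\E[u\|\Lambda^{-1/2}\mu\|]=\sum_{l=1}^d\big(\Lambda^{-1/2}\E[\mu u\nu_l]\big)_l
\le\frac{d(2B+3B)}{2n}.
\]
Both claims follow from $n\ge1$. \qed

\section{Auxiliary Lemmas}
\begin{Lemma}\label{lem:closure}
Part (a) below is unconditional. Parts (b)--(d) hold under
Assumption~\ref{ass:comp}.
\begin{enumerate}
\item[(a)] For a subspace $W\subseteq D_h$, the functions with a slope in $W$ form a
linear space that is closed under pointwise limits and bounded averages.
\item[(b)] Admissible functions form a linear space that is closed under bounded
pointwise limits and bounded averages. Under a policy made of smoothed rules, their
backups to step $t$, and also $Q_t^\pi$, have slopes in $W_t$.
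\item[(c)] For $w\in W_h$ and generic parameters $x,x'$ of the actor,
$\ip{w}{m_x-m_{x'}}$ is admissible.
\item[(d)] $Q_h^\star$ has a slope $w_h^\star\in W_h$, and $\ell_h$ is admissible.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The condition says that the array $(q(s,a)-q(s,a'))_{s,a,a'}$ lies in a fixed
finite-dimensional space. An element of that space is determined by finitely many
fixed coordinates. The space is therefore defined by linear equations, each
involving finitely many coordinates. Limits and averages preserve these equations.

(b) Use (a) and dominated convergence. A policy made of smoothed rules can draw all
its parameters before the episode. They are almost surely generic, so the policy is
an average of members of $\Pi$.

(c) By linearity, assume that $w$ is the slope of $Q_h^{\pi'}$ for some
$\pi'\in\Pi$. Given $\pi\in\Pi$, let $\pi[x]\in\Pi$ follow $\pi$ before step $h$, use
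$x$ at step $h$, and follow $\pi'$ afterwards. For $t<h$, the backup of
$\ip{w}{m_x-m_{x'}}$ under $\pi$ equals $Q_t^{\pi[x]}-Q_t^{\pi[x']}$.

(d) Argue backward in $h$. For each $t>h$, choose a generic $\theta_t$ within $\eta$
of $w_t^\star$. Its greedy rule loses at most $2\eta$ in $Q_t^\star$. The resulting
$\pi\in\Pi$ has $\|Q_h^\pi-Q_h^\star\|_\infty\le2H\eta$. Let $\eta\to0$ and use (a).
Finally, $\ell_h$ is the uniform limit of
$\ip{w_h^\star}{m_\theta-\tm_{w_h^\star}}$ as $\theta\to w_h^\star$ along generic
values. Apply (b) and (c).
\end{proof}

\begin{Lemma}\label{lem:smooth}
Fix $s\in S_t$ and $\Lambda=\Lambda_t$. For all $w,\theta,\theta'\in\R^d$ and $c>0$,
\begin{enumerate}
\item[(a)] $|\ip{w}{\tm_\theta-\tm_{\theta'}}|\le
\osc_w(s)\,\|\theta-\theta'\|_\Lambda/\sigma$;
\item[(b)] $|\ip{w}{\tm_\theta-\tm_{\theta'}}|\le
\osc_{\theta-\theta'}(s)\,\|w\|_\Lambda/\sigma$;
\item[(c)] $\ip{w}{\tm_\theta-\tm_{cw}}\le\osc_\theta(s)/c$;
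\item[(d)] $\ip{\theta}{m_\theta-\tm_\theta}\le\E\osc_g(s)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) holds because the laws of $\theta+g$ and $\theta'+g$ are within total
variation distance $\|\theta-\theta'\|_\Lambda/\sigma$.

The function $\Phi(\theta)=\E\max_a\ip{\theta+g}{\phi(s,a)}$ is smooth and convex,
with $\nabla\Phi(\theta)=\tm_\theta$. By (a),
$|x^\top\nabla^2\Phi\,y|\le\osc_x(s)\|y\|_\Lambda/\sigma$ for all $x,y$. The Hessian is
symmetric, so we may take $x=\theta-\theta'$ and $y=w$ and integrate along the
segment from $\theta'$ to $\theta$. This gives (b).

Monotonicity of $\nabla\Phi$ gives
$c\ip{w}{\tm_\theta-\tm_{cw}}\le\ip{\theta}{\tm_\theta-\tm_{cw}}\le\osc_\theta(s)$,
which is (c). Optimality of $m_{\theta+g}$ gives
$\ip{\theta}{m_\theta-m_{\theta+g}}\le\ip{g}{m_{\theta+g}-m_\theta}\le\osc_g(s)$, and
averaging gives (d).
\end{proof}

\begin{Lemma}\label{lem:ridge}
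Let $\Lambda=\lambda I+\sum_{j=1}^n\hat f_j\hat f_j^\top$. If
$|y_j-\ip{w}{\hat f_j}|\le\eta$ for all $j$, then
\[
\Big\|\Lambda^{-1}\sum_j\hat f_jy_j-w\Big\|_\Lambda\le\sqrt\lambda\,\|w\|+\sqrt n\,\eta .
\]
\end{Lemma}
\begin{proof}
The vector inside the norm equals
$\Lambda^{-1}\big(\sum_j\hat f_j(y_j-\ip{w}{\hat f_j})-\lambda w\big)$. The matrices
$\Lambda^{-1/2}[\hat f_1,\dots,\hat f_n]$ and $\sqrt\lambda\,\Lambda^{-1/2}$ both have
operator norm at most $1$.
\end{proof}

\end{document}
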